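\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\C}{\mathbb C}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[The $L^2$ distance on moduli space]{Scalar curvature and the $L^2$ distance on the moduli space of Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

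\begin{document}

\begin{abstract}
We study the distance that the $L^2$ Riemannian metric induces on the moduli space of Riemannian metrics of a closed spin $n$-manifold. Without constraints, this distance is known to detect only total volume. We prove that it separates isometry classes once paths are subject to a lower bound on scalar curvature. It is even enough to bound the negative part of the scalar curvature in $L^p$ for some $p>\frac32-\frac1{\max\{n,5\}}$, and this exponent is sharp for $n\ge5$. Under the same bound, smooth curves have exactly the length predicted by the formal quotient metric, and lower bounds on scalar curvature pass to limits.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected manifold of dimension $n\ge2$. We write $\M$ for the space of smooth Riemannian metrics on $M$ and $\D$ for the diffeomorphism group. Ebin's $L^2$ metric \cite{Ebin},
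\[
(h,h')_g=\int_M\ip{h}{h'}_g\,d\mu_g ,
\]
is invariant under $\D$. Formally it descends to the moduli space $\M/\D$, where the norm of a tangent vector $h$ is the $L^2$ norm of its divergence-free part $h^\perp$. On Teichm\"uller space this gives the Weil--Petersson metric. Since the $L^2$ metric is only a weak Riemannian metric, its distance function $d$ need not reflect this formal picture.

Clarke described the topology of $d$ on $\M$ in \cite{Clarke}, with the stated aim of understanding $\M/\D$. He asked whether $d$ separates $\D$-orbits, and noted that no positive lower bound was known for the distance between any two orbits of equal volume. Recently, Mio \cite[Thm.~1.1]{Mio} showed that there is none:
\begin{equation}\label{eq:mio}
\inf_{f\in\D}d(g_0,f^*g_1)=\frac4{\sqrt n}\Bigl|\sqrt{\Vol(M,g_0)}-\sqrt{\Vol(M,g_1)}\Bigr|.
\end{equation}
The reason is that a metric can be cut into small pieces and reassembled at almost no cost. On the other hand, Anderson \cite{Anderson} found a rich $L^2$ geometry on moduli spaces of Einstein $4$-manifolds. It is therefore natural to ask how much control on curvature is needed to prevent the collapse \eqref{eq:mio}. We show that very little is needed.

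For a $\D$-invariant subset $\U\subset\M$, let $d_\U([g_0],[g_1])\in[0,\infty]$ be the infimum of the $L^2$ lengths of piecewise smooth paths in $\U$ from $g_0$ to the orbit $[g_1]$. Let $\Sc_g^-$ be the negative part of the scalar curvature. We call $\U$ \emph{$p$-admissible} if
\[
\sup_{g\in\U}\ \frac1{1+\Vol(M,g)}\int_M(\Sc_g^-)^p\,d\mu_g<\infty .
\]
For instance, the set of metrics of positive scalar curvature, or of scalar curvature at least a given constant, is $p$-admissible for every $p$. Our main result is the following.

\begin{theorem*}[Theorems \ref{thm:sep}, \ref{thm:lsc} and \ref{thm:speed}]
Suppose that a finite cover of $M$ is spin, and let $\U$ be $p$-admissible for some
\[
p>\frac32-\frac1{\max\{n,5\}}.
\]
\begin{enumerate}
\item If $d_\U([g_0],[g_1])=0$, then $g_0$ and $g_1$ are isometric.
\item If $d_\U([g_j],[g])\to0$ and $\Sc_{g_j}\ge\sigma$ for a constant $\sigma$, then $\Sc_g\ge\sigma$.
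\item For every smooth path $g_t$ in $\U$,
\[
\lim_{t\to0}\frac{d_\U([g_0],[g_t])}{|t|}=\|(g_0')^\perp\|_{g_0}.
\]
\end{enumerate}
\end{theorem*}

Thus $\U/\D$ is a metric space (possibly with infinite distances), and its infinitesimal structure is the expected one. No bound on Ricci curvature, diameter or Sobolev constants is assumed. The spin hypothesis always holds when $n\le3$.

The proof also yields a distance on the \emph{whole} moduli space. If we multiply the $L^2$ metric by the conformal factor $\int_M(1+\Sc_g^2)\,d\mu_g$, then the induced distance on $\M/\D$ is finite and separates points (Theorem \ref{thm:sep}).

For $n\ge5$, the exponent above is exactly the threshold.

\begin{theorem*}[Theorem \ref{thm:sharp}]
Let $n\ge3$, $1\le q\le\frac32-\frac1n$ and $\Lambda>0$, and let $\U$ be the set of metrics with $\int_M(\Sc_g^-)^q\,d\mu_g<\Lambda$. Then $d_\U$ is given by the right-hand side of \eqref{eq:mio}, and does not separate points.
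\end{theorem*}

The idea of the main theorem is to construct Lipschitz functions on $\U$ from the Dirac operator. Their gradients are energy-momentum tensors of spinors, which the Lichnerowicz formula can bound in $L^2$. Since no Sobolev inequality is available, we use a nonlinear Dirac equation whose solutions cannot concentrate. The key step is a sharp a priori estimate for this equation (Theorem \ref{thm:apriori}).

Several earlier results are close to ours. Michor and Mumford \cite{MM} introduced curvature weights to cure vanishing distances on spaces of submanifolds. Weighted and conformal variants of the $L^2$ metric on $\M$ appear in \cite{BHM,CR}. Statement (2) is an analogue of Gromov's theorem on $C^0$ limits \cite{Gromov}. Mazurowski and Yao \cite{MY} extended that theorem in dimension three to uniformly bi-Lipschitz convergence in measure. Continuity of the Dirac operator under $L^\infty$ perturbations of the metric, with stronger geometric hypotheses, is studied in \cite{BMR}. We use the variation formula of Bourguignon and Gauduchon \cite{BG} and a refined Kato inequality in the sense of \cite{CGH}. The way we recover an isometry from an intertwining operator follows an idea from \cite{ABE}.

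In Section \ref{sec:prelim} we fix notation and collect facts about spinors. Section \ref{sec:F} introduces the Lipschitz functions and proves the a priori estimate. Section \ref{sec:dist} contains the proofs of the theorems above.

\section{Metrics and spinors}\label{sec:prelim}

\subsection{Lengths of paths}

\begin{convention}\label{cvt}
Except in Remark \ref{rmk:forms} and Section \ref{sec:sharp}, a finite cover of $M$ is spin. Lowering $p$ preserves admissibility, so we may write
\[
p=\frac32-\frac2k,\qquad k>2\max\{n,5\},
\]
with $k$ real. The conjugate exponent is $p'=(3k-4)/(k-4)$. In Sections \ref{sec:prelim} and \ref{sec:F}, constants depend only on $n$ and $k$ unless we say otherwise. Integrals are taken over $M$ with the volume measure of the metric at hand, and $\|\cdot\|_q$ is the $L^q$ norm.
\end{convention}

Let $L(\gamma)$ be the $L^2$ length of a path $\gamma_t$, $t\in[0,1]$. We set
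\[
K(g):=\int\bigl(1+(\Sc_g^-)^p\bigr),\qquad
\hat L(\gamma):=\int_0^1K(\gamma_t)^{1/2}\,\|\gamma_t'\|_{\gamma_t}\,dt,
\]
and denote by $\hat d$ the pseudometric on $\M/\D$ defined by $\hat L$. Since $\partial_t\mu_{\gamma_t}=\frac12(\tr\gamma_t')\mu_{\gamma_t}$, we have, in total variation,
\begin{equation}\label{eq:tv}
\|\mu_{\gamma_t}-\mu_{\gamma_0}\|\le C\hat L(\gamma).
\end{equation}
For the same reason, $\sqrt{\Vol}$ is Lipschitz with respect to $L$. Hence $K$ is uniformly bounded along paths of bounded length that start at a given metric and stay in a $p$-admissible set $\U$. In particular, convergence for $d_\U$ implies convergence for $\hat d$.

\subsection{Spinors along a path}

Choose a finite spin cover $\hat M\to M$ defined by a characteristic subgroup of $\pi_1(M)$, so that all diffeomorphisms lift. For $g\in\M$, form the sum of the complex spinor bundles of $\hat M$ over both orientations and all spin structures, and let $\Sigma_g$ be its push-forward to $M$. Every $f\in\D$ is then covered by a unitary isomorphism $\Sigma_{f^*g}\to\Sigma_g$ that preserves Clifford multiplication and the connection.

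We write $\ip\cdot\cdot_\C$ for the Hermitian product and $\ip\cdot\cdot$ for its real part, and $\{e_i\}$ for an orthonormal frame. For $\psi,\psi'\in H^1$, the Dirac operator $D$ satisfies the Lichnerowicz formula
\begin{equation}\label{eq:lich}
\int\ip{D\psi}{D\psi'}=\int\ip{\nabla\psi}{\nabla\psi'}+\tfrac14\Sc\,\ip\psi{\psi'} .
\end{equation}

A path $\gamma_t$ determines isometric identifications of the tangent bundles and of the bundles $\Sigma_{\gamma_t}$, compatible with Clifford multiplication. We call this \emph{transport} along $\gamma$ and usually omit it from the notation. By \cite{BG} (see also \cite[\S5]{BGM}), with $h=\gamma_t'$,
\begin{equation}\label{eq:bg}
\Bigl(\frac d{dt}D\Bigr)\psi=-\frac12\sum_{i,l}h_{il}\,e_i\cdot\nabla_{l}\psi+\frac14(\nabla\tr h-\dv h)\cdot\psi .
\end{equation}
The last term is pointwise orthogonal to $\psi$.

We will work on $E_g:=\Sigma_g\oplus\Sigma_g$. For $u=(\psi,\eta)$, put
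\[
X\cdot u=(X\cdot\eta,X\cdot\psi),\qquad Du=(D\eta,D\psi),\qquad\varepsilon u=(\psi,-\eta).
\]
Formulas \eqref{eq:lich} and \eqref{eq:bg} hold on $E_g$ as well. The operator $P:=D+\varepsilon$ is self-adjoint, and $P^2=D^2+1$. Its inverse $R$ is pseudodifferential of order $-1$, so it is bounded on $L^\infty$ and compact on $L^1$. We also fix a \emph{Parseval frame} of $E_g$, that is, finitely many smooth sections $v_\alpha$ with $u=\sum_\alpha\ip u{v_\alpha}_\C v_\alpha$ for all $u$.

\subsection{Two inequalities}

Since $k>10$, we can fix $r$ with
\[
\max\{2k+6,\,6p'\}\le r<3k-4.
\]
We define $[u]:=\|u\|_r+\|Du\|_{r/(k+1)}$. The first lemma shows that this norm controls derivatives, with no need for a Sobolev inequality.

\begin{lemma}\label{lem:power}
For $u\in H^1$ and $q\in\{0,2,4\}$,
\begin{equation}\label{eq:power}
\int|u|^q|\nabla u|^2\le2\int|u|^q|Du|^2+\frac14\int\Sc^-|u|^{q+2}.
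\end{equation}
If $K(g)\le\Lambda$, then with constants depending also on $\Lambda$,
\[
\|\nabla u\|_2\le C[u],\qquad\bigl\||u||\nabla v|\bigr\|_2\le C[u][v],\qquad\bigl\||u|^2|\nabla u|\bigr\|_2\le C\|u\|_r^2[u].
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:lich} to $u$ and $wu$, where $w=\min\{|u|,N\}^q$. On $\{|u|<N\}$, the derivative of $w$ contributes $qw|\nabla|u||^2$ on the right, and at most $qw|\nabla|u||\,|Du|$ on the left. Young's inequality and the limit $N\to\infty$ give \eqref{eq:power}. The other estimates follow from H\"older's inequality. For the second one, we also polarize the sesquilinear map $(u,v)\mapsto u\otimes\overline{\nabla v}$.
\end{proof}

The second lemma is a form of the refined Kato inequality.

\begin{lemma}\label{lem:kato}
Near a point where $\psi\ne0$, let $\hat\psi=\psi/|\psi|$ and $\xi=\nabla\log|\psi|$, and let $m$ be the vector with components $\ip{D\psi}{e_i\cdot\psi}/|\psi|^2$. Then $\zeta:=|D\psi|^2/|\psi|^2-|m|^2\ge0$, and
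\[
|\nabla\hat\psi|^2\ge\frac{|\xi-m|^2}{n-1}+\frac\zeta n .
\]
\end{lemma}

\begin{proof}
The spinors $e_i\cdot\hat\psi$ are orthonormal, and the components of $D\hat\psi$ along them form the vector $m-\xi$. So $\zeta\ge0$ and $|D\hat\psi|^2=|\xi-m|^2+\zeta$. Put $t_i=\nabla_i\hat\psi+\frac1ne_i\cdot D\hat\psi$. Then $|t|^2=|\nabla\hat\psi|^2-\frac1n|D\hat\psi|^2$. Since $\sum e_i\cdot t_i=0$, we have $|t_1|^2\le\frac{n-1}n|t|^2$. If $e_1$ is parallel to $\xi-m$, then $|\ip{t_1}{\hat\psi}|=|\xi-m|/n$, and the claim follows.
\end{proof}

\section{The functional $F$}\label{sec:F}

\subsection{Motivation and definition}

A first candidate for a Lipschitz function on $\M$ is $g\mapsto(R_g\phi,\phi)_g$, where $\phi$ is a bounded section. By \eqref{eq:bg}, its gradient has size about $|u||\nabla u|$ for $u=R_g\phi$. Lemma \ref{lem:power} would bound this in $L^2$ if we had high integrability of $u$. To obtain it, we modify the equation $Pu=\phi$ wherever $u$ is large:
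\begin{equation}\label{eq:nl}
Du+\nu(u)=\phi,\qquad\nu(\psi,\eta):=\bigl(\max\{1,|\psi|\}^k\psi,\ -\max\{1,|\eta|\}^k\eta\bigr).
\end{equation}
Throughout this section, $\phi$ is a measurable section of $E_g$ with $|\phi|\le1$.

\begin{lemma}\label{lem:exist}
Equation \eqref{eq:nl} has a unique solution $u=(\psi,\eta)\in H^1$. It satisfies
\begin{equation}\label{eq:finite}
\int|u|^{k+2}+|\psi|^k|\nabla\psi|^2+|\eta|^k|\nabla\eta|^2<\infty,
\end{equation}
and the solutions for two right-hand sides satisfy $\|u-u'\|_2\le\|\phi-\phi'\|_2$.
\end{lemma}

\begin{proof}
The operator $\varepsilon D$ is skew-adjoint, and $\varepsilon\nu$ is the gradient of a function with Hessian at least $1$. This gives uniqueness and the last assertion.

For existence, first replace $\nu$ by $\nu_N(u)=(a\psi,-b\eta)$, where $a=\min\{N,\max\{1,|\psi|\}\}^k$ and $b$ is defined in the same way from $\eta$. With $c=(k+1)N^k$, the map
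\[
u\mapsto(\varepsilon D+c)^{-1}(cu-\varepsilon\nu_N(u)+\varepsilon\phi)
\]
is a contraction of $L^2$. Its fixed point lies in $H^1$ and solves the truncated equation. Pairing that equation with $\varepsilon u$ gives $\int a|\psi|^2+b|\eta|^2\le\Vol(M,g)$.

Now add \eqref{eq:lich} for the pairs $(\psi,a\psi)$ and $(\eta,b\eta)$. On the left, the terms $\ip{b\eta}{D(a\psi)}$ and $-\ip{a\psi}{D(b\eta)}$ cancel after integration. Since $|\nabla(a\psi)|\le(k+1)a|\nabla\psi|$, we get
\[
\int a|\nabla\psi|^2+b|\nabla\eta|^2\le C\int a|\nabla\psi|+b|\nabla\eta|+\Sc^-(a|\psi|^2+b|\eta|^2).
\]
As $a\le1+a|\psi|^2$, and likewise for $b$, the left side is bounded independently of $N$. Let $N\to\infty$ along a subsequence that converges weakly in $H^1$ and almost everywhere. The terms $\nu_N(u)=\phi-Du$ are bounded in $L^2$, so the limit solves \eqref{eq:nl}. Lower semicontinuity gives \eqref{eq:finite}.
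\end{proof}

\begin{definition}
Let $H(t)=\int_0^ts\max\{1,s\}^k\,ds$, and put
\[
\ell(u):=\tfrac12\ip{Du}u+H(|\psi|)-H(|\eta|)-\ip\phi u .
\]
Let $Q(u)$ be the symmetric part of the tensor $\ip{e_i\cdot\nabla_lu}u$. For the solution $u$ of \eqref{eq:nl}, we define
\[
F_g(\phi):=\int\ell(u),\qquad\T_g(\phi):=-\tfrac14Q(u)+\tfrac12\ell(u)\,g .
\]
\end{definition}

If $|R\phi|\le1$, then $u=R\phi$, and
\begin{equation}\label{eq:linear}
F_g(\phi)=-\tfrac12(R\phi,\phi)_g,\qquad\T_g(\phi)=-\tfrac14\bigl(Q(u)+\ip{Pu}u\,g\bigr).
\end{equation}

The functional $\mathcal L=\int\ell$ on $H^1\cap L^{k+2}$ is convex in $\psi$ and concave in $\eta$, and the solution of \eqref{eq:nl} is a saddle point of it. If $\tilde{\mathcal L}$ is a second such functional, with saddle point $(\tilde\psi,\tilde\eta)$ and value $\tilde F$, it follows that
\begin{equation}\label{eq:saddle}
(\tilde{\mathcal L}-\mathcal L)(\tilde\psi,\eta)\le\tilde F-F\le(\tilde{\mathcal L}-\mathcal L)(\psi,\tilde\eta).
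\end{equation}
Together with Lemma \ref{lem:exist}, this shows that when $|\phi+\chi|\le1$,
\begin{equation}\label{eq:taylor}
|F_g(\phi+\chi)-F_g(\phi)+(u,\chi)_g|\le\|\chi\|_2^2 .
\end{equation}

\subsection{The a priori estimate}

In this subsection we use the notation
\[
x=|\psi|,\quad y=|\eta|,\quad a=x^k,\quad b=y^k,\quad S=z^{k+2}=x^{k+2}+y^{k+2},\quad\omega=z^{-6}.
\]
For a function $w$, set
\begin{align*}
I(\psi,w)&:=\ip{\nabla\psi}{\nabla(w\psi)}-\ip{D\psi}{D(w\psi)},\\
I_0(w)&:=\ip{D(w\psi)}\eta-\ip{w\psi}{D\eta}.
\end{align*}
The first expression integrates to a scalar curvature term, and the second integrates to zero. We will compare
\[
\I:=I(\psi,\omega a)+I(\eta,\omega b)+\frac{k-4}{k-3}\,I_0(\omega ab)
\qquad\text{with}\qquad
\G:=\omega\bigl(a|\nabla\psi|^2+b|\nabla\eta|^2\bigr).
\]
The weights $\omega a$, $\omega b$ and $\omega ab$ are $C^1$ functions of $u$. So $\I$ and $\G$ are continuous functions of the pointwise values of $u$ and $\nabla u$. The next lemma is purely algebraic.

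\begin{lemma}\label{lem:alg}
There is $c>0$ such that $\I\ge c\,\G$ at any point where $D\psi=b\eta$ and $D\eta=-a\psi$.
\end{lemma}

\begin{proof}
By continuity we may assume $x,y>0$. Let $\xi_1,m_1,\zeta_1$ and $\xi_2,m_2,\zeta_2$ be the quantities of Lemma \ref{lem:kato} for $\psi$ and $\eta$. Put $\alpha=x^{k+2}$ and $\beta=y^{k+2}$, and let $J$ be the vector with components $\ip{e_i\cdot\psi}\eta$. The hypothesis gives $\alpha m_1=\beta m_2=abJ$. Define
\begin{gather*}
X=\frac{\alpha\xi_1+\beta\xi_2}{\sqrt S},\qquad Y=\sqrt{\frac{\alpha\beta}S}\,(\xi_1-\xi_2),\qquad v=\sqrt{\frac S{\alpha\beta}}\,abJ,\\
\rho=\frac{2\sqrt{\alpha\beta}}S,\qquad\tau=\frac{\alpha-\beta}S,\qquad\mathcal E=\alpha|\nabla\hat\psi|^2+\beta|\nabla\hat\eta|^2,\qquad Z=\alpha\zeta_1+\beta\zeta_2 .
\end{gather*}
Then $\rho^2+\tau^2=1$ and $\nabla\log\omega=-6X/\sqrt S$. Direct substitution gives
\begin{gather*}
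\alpha|\xi_1|^2+\beta|\xi_2|^2=|X|^2+|Y|^2,\qquad\G/\omega=\mathcal E+|X|^2+|Y|^2,\\
\alpha|m_1|^2+\beta|m_2|^2=|v|^2,\qquad a|D\psi|^2+b|D\eta|^2=abS=|v|^2+Z,\\
ab\ip J{\xi_1+\xi_2}=\ip v{\rho X-\tau Y},\qquad ab\ip J{\nabla\log\omega}=-3\rho\ip vX .
\end{gather*}
We also have
\[
I(\psi,w)=w(|\nabla\psi|^2-|D\psi|^2)+x^2\ip{\nabla w}{\xi_1-m_1},\qquad I_0(w)=wS+\ip{\nabla w}J,
\]
and the analogous formula for $I(\eta,w)$. Collecting terms, we find
\begin{equation}\label{eq:I}
\frac\I\omega=\mathcal E+(k-5)|X|^2+2\rho\ip vX+(k+1)|Y|^2+\frac{k\tau}{k-3}\ip vY-\frac{|v|^2+Z}{k-3}.
\end{equation}
Since $k>2n$, Lemma \ref{lem:kato} implies
\begin{equation}\label{eq:E}
\frac{2n}k\,\mathcal E\ge\frac2{k-2}\bigl(|X-\rho v|^2+|Y+\tau v|^2\bigr)+\frac2kZ .
\end{equation}
Insert this in \eqref{eq:I}. The resulting coefficient of $Z$ is $\frac2k-\frac1{k-3}>0$, so we may drop that term. With $c_0=\frac{k-4}{(k-2)(k-3)}$, what remains is
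\begin{align*}
\frac\I\omega\ge{}&\Bigl(1-\frac{2n}k\Bigr)\mathcal E+c_0\,|(k-3)X+\rho v|^2\\
&+\frac{k(k-1)}{k-2}|Y|^2+\Bigl(\frac k{k-3}+\frac4{k-2}\Bigr)\ip Y{\tau v}+c_0|\tau v|^2 .
\end{align*}
The second line is a positive definite form in $(Y,\tau v)$. Indeed, for $k\ge10$ its middle coefficient is at most $\frac{10}7+\frac12<2$, while the product of its outer coefficients exceeds $1$. So $\I/\omega$ controls $\mathcal E$, $|Y|^2$ and $|(k-3)X+\rho v|^2$. By \eqref{eq:E} it also controls $|X-\rho v|^2$, and hence $|X|^2$.
\end{proof}

Integrating this inequality gives an estimate in which the geometry enters only through $K(g)$.

\begin{theorem}\label{thm:apriori}
The solution of \eqref{eq:nl} satisfies
\[
\int|u|^{3k-4}\le CK(g),\qquad\|\T_g(\phi)\|_2^2\le CK(g).
\]
\end{theorem}

\begin{proof}
We have $D\psi=b\eta+\phi_1$ and $D\eta=-a\psi+\phi_2$, with $|\phi_1|,|\phi_2|\le2$. The derivatives $\nabla_i\psi+\frac1ne_i\cdot\phi_1$ and $\nabla_i\eta+\frac1ne_i\cdot\phi_2$ therefore satisfy the hypothesis of Lemma \ref{lem:alg}. Measured by the quadratic form $\G$, this correction has size at most $Cz^{k-6}$.

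As a function of $\nabla u$, the quantity $\I$ is the sum of a quadratic form bounded by $C\G$ and a linear form bounded by $C(\omega abS)^{1/2}\G^{1/2}$. The equation gives $\omega abS\le C(\G+z^{k-6})$. Lemma \ref{lem:alg} and Young's inequality thus yield
\[
c\,\G-Cz^{k-6}\le\I\le C(\G+z^{k-6}).
\]
By \eqref{eq:finite}, $\G$ and $z^{k-4}$ are integrable.

Multiply the three weights in $\I$ by $\theta(z/N)$, where $\theta$ is a compactly supported cut-off equal to $1$ near $0$. The test spinors then lie in $H^1$. The gradient of the cut-off is bounded by $C|\nabla\log\omega|$, so the integrands remain dominated by $C(\G+z^{k-6})$. Using \eqref{eq:lich} and letting $N\to\infty$, we obtain $\int\I=-\frac14\int\Sc\,z^{k-4}$. Hence
\begin{equation}\label{eq:G}
\int\G\le C\int z^{k-6}+\Sc^-z^{k-4}.
\end{equation}

Next, use $\int I_0(w)=0$ with $w=\min\{z,N\}^{2k-6}$. Since $\G\ge z^{k-6}|\nabla z|^2$, this gives
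\[
\int wS\le C\int wz+C\int_{\{z<N\}}z^{2k-5}|\nabla z|
\le C\int wz+C\Bigl(\int wS\Bigr)^{1/2}\Bigl(\int\G\Bigr)^{1/2}.
\]
Absorbing terms and letting $N\to\infty$, we get $\int z^{3k-4}\le C\int(1+\G)<\infty$. Combine this with \eqref{eq:G}. Because $(k-4)p'=3k-4$, Young's inequality proves the first estimate.

For the second, note that $|Du|\le C(1+|u|)^{k+1}$. By \eqref{eq:power},
\[
\|\T_g(\phi)\|_2^2\le C\int(1+|u|)^{2k+4}+\Sc^-|u|^4\le CK(g).\qedhere
\]
\end{proof}

\subsection{Dependence on the metric}

We can now show that $F$ is Lipschitz, with gradient $\T$.

\begin{theorem}\label{thm:lip}
If $\phi$ is transported along a path $\gamma$, then
\[
F_{\gamma_1}(\phi)-F_{\gamma_0}(\phi)=\int_0^1\bigl(\T_{\gamma_t}(\phi),\gamma_t'\bigr)_{\gamma_t}\,dt .
\]
In particular, $|F_{\gamma_1}(\phi)-F_{\gamma_0}(\phi)|\le C\hat L(\gamma)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:apriori}, the solutions $u_t$ are bounded in $H^1\cap L^{3k-4}$. By compactness and uniqueness, they depend continuously on $t$, weakly in $H^1$ and strongly in $L^{k+2}$. For fixed $u$, formula \eqref{eq:bg} gives
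\[
\partial_t\mathcal L_t(u)=\int\ip{-\tfrac14Q(u)+\tfrac12\ell(u)\gamma_t}{\gamma_t'}.
\]
This expression is continuous in $(t,u)$ for that mode of convergence. So \eqref{eq:saddle} shows that $F_{\gamma_t}(\phi)$ is differentiable, with derivative $(\T_{\gamma_t}(\phi),\gamma_t')$. The last statement follows from Theorem \ref{thm:apriori}.
\end{proof}

We will also need uniform continuity of the gradient in $\phi$.

\begin{lemma}\label{lem:cont}
Suppose that $K(g_j)$ is bounded, $|\phi_j|,|\phi_j'|\le1$, and $\|\phi_j-\phi_j'\|_1\to0$, with norms taken for $g_j$. Then $\|\T_{g_j}(\phi_j)-\T_{g_j}(\phi_j')\|_2\to0$.
\end{lemma}

\begin{proof}
The difference of the solutions tends to zero in $L^2$ by Lemma \ref{lem:exist}, and in $L^r$ by Theorem \ref{thm:apriori} and interpolation. The equation then gives $[u_j-u_j']\to0$. Lemma \ref{lem:power} handles the term $Q$, and H\"older's inequality handles $\ell$.
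\end{proof}

\section{Distances on the moduli space}\label{sec:dist}

From here on, constants may depend on the fixed metrics and bounds under discussion, but not on the sequence index $j$.

\subsection{Separation of orbits}

Let $\gamma$ be a path from $g$ to $f^*\tilde g$. Transport along $\gamma$, followed by a lift of $f$, gives a unitary bundle isomorphism $E_g\to E_{\tilde g}$. We denote its action on sections by $W$. When the path is short, $W$ almost intertwines the two Dirac operators.

\begin{lemma}\label{lem:comm}
We have $\|(R_{\tilde g}W-WR_g)\phi\|_1\le C\hat L(\gamma)\|\phi\|_\infty$. The constant depends only on $n$, $k$ and the norms of $R_g$ and $R_{\tilde g}$ on $L^\infty$.
\end{lemma}

\begin{proof}
If $\|\phi\|_\infty$ and $\|\chi\|_\infty$ are small in terms of these norms, then \eqref{eq:linear} applies to $\phi\pm\chi$ at both ends of $\gamma$. Polarization, Theorem \ref{thm:lip} and the variation of the volume measure give
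\begin{multline}\label{eq:comm}
\bigl((R_{\tilde g}W-WR_g)\phi,W\chi\bigr)_{\tilde g}\\
=-\frac12\int_0^1\bigl(\T_{\gamma_t}(\phi+\chi)-\T_{\gamma_t}(\phi-\chi)+\ip{R_g\phi}\chi\gamma_t,\ \gamma_t'\bigr)_{\gamma_t}dt .
\end{multline}
The right side is at most $C\hat L(\gamma)$ in absolute value. Take the supremum over $\chi$ and rescale $\phi$.
\end{proof}

It is convenient to view sections of $E_g$ as equivariant functions on its unitary frame bundle $\mathcal F_g$, which is a compact manifold. Then $W\phi=\phi\circ\hat W$ for an equivariant map $\hat W:\mathcal F_{\tilde g}\to\mathcal F_g$.

Finitely many smooth sections embed $\mathcal F_g$ in a vector space. One can take the $v_\alpha$ and their products with the coordinates of an embedding of $M$. Embeddings are open in the $C^1$ topology, so we may fix such an embedding $\Phi$ whose components are eigensections of $P$.

By a \emph{symmetry} we mean a unitary bundle isomorphism that covers an isometry and preserves Clifford multiplication, $\nabla$ and $\varepsilon$.

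\begin{lemma}\label{lem:compact}
Suppose that $g$ and $\tilde g$ have equal volume. Let $W_j:E_g\to E_{\tilde g}$ be unitary bundle isomorphisms covering diffeomorphisms, such that $(R_{\tilde g}W_j-W_jR_g)\phi\to0$ in $L^1$ for all smooth $\phi$. Then there are a subsequence and a symmetry $W$ with $W_j\phi\to W\phi$ almost everywhere, for all smooth $\phi$.
\end{lemma}

\begin{proof}
For smooth $\phi$, we have $W_j\phi=R_{\tilde g}W_jP\phi+o(1)$ in $L^1$, so this sequence is precompact. Applying this to $\Phi$, we find a subsequence along which $\hat W_j$ converges almost everywhere to an equivariant map $\hat W$. The operator $W\phi=\phi\circ\hat W$ satisfies $R_{\tilde g}W=WR_g$. Hence $W\phi=R_{\tilde g}^NWP^N\phi$ for every $N$, and $W\phi$ is smooth. Taking $\phi=\Phi$ shows that $\hat W$ agrees almost everywhere with a smooth map. This map covers a smooth map $f:M\to M$.

We now have $P_{\tilde g}W=WP_g$. Commuting with a real function $a$ gives
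\[
\nabla(a\circ f)\cdot W\phi=W(\nabla a\cdot\phi).
\]
Thus $|\nabla(a\circ f)|_{\tilde g}=|\nabla a|_g\circ f$ for all $a$, so $f$ is a local isometry. The volumes agree, so it is an isometry, and $W$ preserves Clifford multiplication. Finally, the identity $[P^2,a]=-2\nabla_{\nabla a}-\Delta a$ shows that $W$ preserves $\nabla$. It then preserves $D$ and $\varepsilon=P-D$.
\end{proof}

\begin{theorem}\label{thm:sep}
The pseudometric $\hat d$ is a metric on $\M/\D$. Consequently, $d_\U$ separates points for every $p$-admissible $\U$. The same holds for the distance on $\M/\D$ defined by the Riemannian metric $\bigl(\int(1+\Sc_g^2)\bigr)(\cdot,\cdot)_g$.
\end{theorem}

\begin{proof}
If $\hat d([g],[\tilde g])=0$, then the volumes agree by \eqref{eq:tv}. Lemmas \ref{lem:comm} and \ref{lem:compact} produce an isometry. The statement about $d_\U$ follows from the discussion after \eqref{eq:tv}, and the last one from $K(g)\le2\int(1+\Sc_g^2)$.
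\end{proof}

\begin{remark}\label{rmk:forms}
On an arbitrary closed manifold, Theorem \ref{thm:sep} holds with the norm $|\mathrm{Rm}|$ of the curvature tensor in place of $\Sc^-$ and $\Sc$. To see this, take $\Sigma_g$ to be the bundle of complex differential forms and $D=d+d^*$. The curvature term in \eqref{eq:lich} is then bounded by $C|\mathrm{Rm}|$. Formula \eqref{eq:bg} acquires a further term of order zero that is linear in $\nabla h$. After integration by parts, this adds a tensor bounded by $C|u||\nabla u|$ to $\T$. The rest of the proof is unchanged.
\end{remark}

\subsection{Convergence and scalar curvature}

Let $\gamma^j$ be paths from $g$ to $g_j$ with $\hat L(\gamma^j)\to0$, and assume that $K(g_j)$ is bounded. We identify spinors and tangent vectors by transport. Norms and derivatives of quantities with index $j$ are taken for $g_j$. We write $\theta_j\rightharpoonup\theta$ if $(\mu_{g_j}/\mu_g)^{1/2}\theta_j$ converges weakly to $\theta$ in $L^2(\mu_g)$. By \eqref{eq:tv}, the factor here tends to $1$ in $L^2(\mu_g)$.

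We say that a sequence $u_j\in H^1$ \emph{approximates} a smooth section $u$ of $E_g$ if
\[
\|u_j-u\|_r+\|Du_j-Du\|_{r/(k+1)}\to0 ,
\]
where $Du$ is computed with $g$.

\begin{lemma}\label{lem:approx}
Let $u$ be a smooth section of $E_g$.
\begin{enumerate}
\item If $|u|\le1$ and $|Pu|\le\frac12$, then the solutions $u_j$ of \eqref{eq:nl} for $g_j$ and $\phi=Pu$ approximate $u$. By scaling, every smooth section has an approximating sequence.
\item If $u_j$ approximates $u$, then $\nabla u_j\rightharpoonup\nabla u$.
\item In the situation of \emph{(1)},
\[
\limsup\|\T_{g_j}(Pu)-\T_g(Pu)\|_2\le C\|u\|_\infty^{3/2}\|u\|_{C^1}^{1/2},
\]
with $C$ independent of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $|\chi|\le1$ and $0<t\le\frac12$. Apply \eqref{eq:taylor} to $\phi+t\chi$, for both $g$ and $g_j$. By Theorem \ref{thm:lip} and \eqref{eq:tv},
\[
|(u_j-u,\chi)_{g_j}|\le C\hat L(\gamma^j)/t+Ct .
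\]
So $\|u_j-u\|_1\to0$. Theorem \ref{thm:apriori} improves this to convergence in $L^r$, and the equation gives the convergence of $Du_j$.

(2) Let $u_j,v_j,w_j,w_j'$ approximate $u,v,w,w'$. By Lemma \ref{lem:power}, the functions $q_j=\ip{u_j}{v_j}_\C$ have gradients bounded in $L^2$. Let $Z_j$ be the vector field with components $\ip{e_i\cdot w_j}{w_j'}_\C$. Then
\[
\dv Z_j=\ip{Dw_j}{w_j'}_\C-\ip{w_j}{Dw_j'}_\C .
\]
The quantities $q_j$, $Z_j$ and $\dv Z_j$ converge strongly in $L^2$ to their counterparts $q$, $Z$ and $\dv Z$ for $g$. Integration by parts gives $\int Z_j(q_j)\to\int Z(q)$. The fields $Z$ span all smooth vector fields, as one sees by summing over $w=v_\alpha$ and $w'=X\cdot v_\alpha$. Therefore $\nabla q_j\rightharpoonup\nabla q$.

Pass to a subsequence along which the derivatives of sequences approximating the $v_\alpha$ converge weakly, say to $\nabla v_\alpha+\theta_\alpha$. Let $\nabla u+\theta$ be any weak limit point of $\nabla u_j$. The previous paragraph and the Leibniz rule give $\ip\theta{v_\alpha}_\C=-\ip u{\theta_\alpha}_\C$. Thus $\theta=\Omega u$ for an endomorphism-valued $L^2$ one-form $\Omega$ that does not depend on $u$. Taking $v=u$ shows that $\Omega$ is skew-Hermitian.

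By \eqref{eq:lich} and lower semicontinuity,
\[
\|\nabla u+\Omega u\|_2^2\le\|Du\|_2^2+C\|u\|_\infty^2 .
\]
Insert $u=e^{i\lambda a}w$, with $a$ a real function. By \eqref{eq:lich} for $g$, this yields $\lambda\int\ip{iw}{\Omega(\nabla a)w}\le C$ for all real $\lambda$, with $C$ independent of $\lambda$. So the integral vanishes for all $a$ and $w$. Since $i\Omega$ is Hermitian, $\Omega=0$.

(3) Let $\theta_j=\nabla u_j-\nabla u$. By (2) and \eqref{eq:lich},
\[
\limsup\|\theta_j\|_2^2=\limsup\|\nabla u_j\|_2^2-\|\nabla u\|_2^2\le C\|u\|_\infty^2 .
\]
Lemma \ref{lem:power} gives $\limsup\||u_j|^2\theta_j\|_2\le C\|u\|_\infty^2\|u\|_{C^1}$. By the Cauchy--Schwarz inequality,
\[
\limsup\||u_j|\theta_j\|_2^2\le C\|u\|_\infty^3\|u\|_{C^1}.
\]
Now $|Q(u_j)-Q(u)|\le C(|u_j||\theta_j|+|u_j-u||\nabla u|)$, and $\ell(u_j)\to\ell(u)$ in $L^2$. The claim follows.
\end{proof}

Part (2) of the lemma shows that scalar curvature can only increase in the limit.

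\begin{theorem}\label{thm:lsc}
If $\hat d([g_j],[g])\to0$, then for all $\sigma\in\mathbb R$ and $q\in[p,\infty]$,
\[
\|(\Sc_g-\sigma)^-\|_{L^q(\mu_g)}\le\liminf\|(\Sc_{g_j}-\sigma)^-\|_{L^q(\mu_{g_j})}.
\]
In particular, lower bounds on scalar curvature are preserved under $d_\U$-convergence when $\U$ is $p$-admissible.
\end{theorem}

\begin{proof}
We may assume that the norms on the right converge to a finite limit, so that $K(g_j)$ is bounded. Choose the representatives $g_j$ to be endpoints of short paths from $g$. If $u_j$ approximates $u$, then \eqref{eq:lich} and Lemma \ref{lem:approx}(2) give
\[
\int(\sigma-\Sc_g)|u|^2\le\liminf\int(\sigma-\Sc_{g_j})|u_j|^2 .
\]
Sum this over $u=av_\alpha$, where $a$ is a smooth function, and apply H\"older's inequality. Since $2q'\le r$, we obtain
\[
\int(\sigma-\Sc_g)a^2\le\|a^2\|_{q'}\lim\|(\Sc_{g_j}-\sigma)^-\|_q.
\]
The theorem follows by duality.
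\end{proof}

\subsection{Lengths in the moduli space}

Let $\U$ be $p$-admissible, and let $g_t$ be a smooth path in $\U$ with $g_0=g$. Suppose that $t_j\downarrow0$, and that $\gamma^j$ are paths in $\U$ from $g$ to the orbit of $g_{t_j}$ with $L(\gamma^j)\le Ct_j$. We identify $E_{g_t}$ with $E_g$ by transport along $g_t$. The maps $W_j$ determined by $\gamma^j$ then act on sections of $E_g$.

The next lemma says that, after correction by a symmetry, $W_j$ agrees to first order with an infinitesimal bundle automorphism.

\begin{lemma}\label{lem:normal}
After passing to a subsequence, there exist symmetries $U_j$ and $U$ of $E_g$, vector fields $X_j$, and skew-Hermitian endomorphisms $A_j$ with the following properties. We have $\|X_j\|_1+\|A_j\|_1\le Ct_j$. For each smooth $\phi$, we have $U_j\phi\to U\phi$ in $L^1$, and $V_j:=W_jU_j$ satisfies
\[
\|V_j\phi-\phi\|_2^2=o(t_j),\qquad\|V_j\phi-\phi-\nabla_{X_j}\phi-A_j\phi\|_1=o(t_j).
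\]
\end{lemma}

\begin{proof}
We have $R_{g_t}-R=O(t)$ on $L^\infty$. By Lemma \ref{lem:comm}, the sequence $t_j^{-1}(RW_j-W_jR)\phi$ is therefore bounded in $L^1$. It is also uniformly integrable. Indeed, if the sections $W_j\chi_j$ are uniformly small and are supported in sets whose volumes tend to zero, then the right side of \eqref{eq:comm} is $o(t_j)$, by \eqref{eq:tv} and Lemma \ref{lem:cont}.

By Lemma \ref{lem:compact}, we may assume that $W_j$ converges to a symmetry, which we call $U^{-1}$. Choose a symmetry $U_j$ that minimizes $\|W_jU_j\Phi-\Phi\|_1$ up to an error $t_j$, and put
\[
\epsilon_j=t_j+\|V_j\Phi-\Phi\|_1 .
\]
Then $\epsilon_j\to0$. Since $\Phi$ is an embedding, $V_j\phi\to\phi$ in $L^1$ for all smooth $\phi$. So $W_j(U_j\phi-U\phi)\to0$ in $L^1$, and \eqref{eq:tv} gives $U_j\phi\to U\phi$.

Suppose that $P\phi=\kappa\phi$. The sequence $y_j=(V_j\phi-\phi)/\epsilon_j$ is bounded in $L^1$, and
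\begin{equation}\label{eq:y}
\kappa^{-1}y_j=Ry_j-\epsilon_j^{-1}(RW_j-W_jR)U_j\phi .
\end{equation}
The sections $U_j\phi$ stay in a bounded subset of one eigenspace, and $R$ is compact on $L^1$. Hence $y_j$ is uniformly integrable. As $V_j\phi-\phi$ is bounded and tends to zero in measure, it follows that
\begin{equation}\label{eq:quad}
\|V_j\Phi-\Phi\|_2^2=o(\epsilon_j).
\end{equation}

Define an invariant vector field $Y_j$ on $\mathcal F_g$ by letting $Y_j\Phi$ be the component of $V_j\Phi-\Phi$ tangent to $\Phi(\mathcal F_g)$. It acts on sections in the form $\nabla_{X_j}+A_j$, and $\|Y_j\|_1\le C\epsilon_j$. By Taylor's theorem, every smooth $\phi$ satisfies
\begin{equation}\label{eq:Y}
|V_j\phi-\phi|\le C_\phi|V_j\Phi-\Phi|,\qquad|V_j\phi-\phi-Y_j\phi|\le C_\phi|V_j\Phi-\Phi|^2 .
\end{equation}
It only remains to show that $\epsilon_j\le Ct_j$.

If not, we may assume that $t_j/\epsilon_j\to0$. The last term of \eqref{eq:y} then tends to zero, so $y_j$ is precompact in $L^1$, and its limit points are eigensections with eigenvalue $\kappa$. By \eqref{eq:quad} and \eqref{eq:Y}, a subsequence of $Y_j/\epsilon_j$ converges in $L^1$ to an invariant vector field $Y$ that preserves every eigenspace. In particular $Y\Phi$ is smooth, and hence so is $Y$. Its flow $e^{sY}$ commutes with $P$, and so consists of symmetries by the proof of Lemma \ref{lem:compact}. But in $L^1$,
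\[
V_je^{-\epsilon_jY}\Phi-\Phi=(V_j\Phi-\Phi)-\epsilon_jV_jY\Phi+O(\epsilon_j^2)=o(\epsilon_j).
\]
The choice of $U_j$ now gives $\epsilon_j\le2t_j+o(\epsilon_j)$, a contradiction.
\end{proof}

To compute the speed of $[g_t]$, we apply Theorem \ref{thm:lip} to rapidly oscillating spinors. They are chosen so that their tensors $\T$ add up, to leading order, to a multiple of the velocity.

\begin{theorem}\label{thm:speed}
Let $\U$ be $p$-admissible. For every smooth path $g_t$ in $\U$,
\[
\lim_{t\to0}\frac{d_\U([g_0],[g_t])}{|t|}=\|(g_0')^\perp\|_{g_0}.
\]
Hence the $d_\U$-length of the curve $[g_t]$ is $\int\|(g_t')^\perp\|_{g_t}\,dt$.
\end{theorem}

\begin{proof}
Every symmetric tensor is the sum of a divergence-free tensor and a Lie derivative of $g=g_0$. After pulling $g_t$ back by a flow, we may thus assume that $h=g_0'$ is divergence-free. The path $g_t$ itself gives the upper bound. For the lower bound, take $t_j$ and $\gamma^j$ as above, with $L(\gamma^j)/t_j\to c$. We must show that $c\ge\|h\|_2$.

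Let $B$ be the symmetric tensor with $B+(\tr B)g=h$. We can choose finitely many real functions $a_\beta$ and smooth sections $w_\beta$ such that
\begin{equation}\label{eq:density}
\sum_\beta da_\beta\otimes w_\beta w_\beta^*=\frac1{\operatorname{rank}E_g}\sum_{l,m}B_{lm}\,e^l\otimes(ie_m\cdot).
\end{equation}
Indeed, the right side is a one-form with values in Hermitian endomorphisms. It is therefore a finite sum of terms $da\otimes\Theta$ with $\Theta$ positive definite, and $\Theta=\sum_\alpha(\Theta^{1/2}v_\alpha)(\Theta^{1/2}v_\alpha)^*$. Let $J_\beta$ be the vector field with components $\ip{ie_l\cdot w_\beta}{w_\beta}$. Taking traces in \eqref{eq:density} gives $\sum_\beta da_\beta\otimes J_\beta=B$.

For $\lambda\ge1$, put
\[
u_\beta=\epsilon e^{i\lambda a_\beta}w_\beta,\qquad\phi_\beta=Pu_\beta=\epsilon e^{i\lambda a_\beta}(i\lambda\nabla a_\beta\cdot w_\beta+Pw_\beta).
\]
Here $\epsilon=\epsilon(\lambda)>0$ is so small that $|\phi_\beta|\le\frac12$, and that \eqref{eq:linear} applies for all the metrics $g_{t_j}$ and $g$ to sections bounded by $\max_\beta\|\phi_\beta\|_\infty$. Below, the constants in $O(\cdot)$ do not depend on $\lambda$, while $o(\cdot)$ refers to $j\to\infty$ with $\lambda$ fixed. By \eqref{eq:linear},
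\begin{equation}\label{eq:sumT}
\sum_\beta\T_g(\phi_\beta)=-\tfrac14\epsilon^2\bigl(\lambda h+O(1)\bigr).
\end{equation}

We estimate $\Delta_j:=\sum_\beta\bigl(F_{g_{t_j}}(V_j\phi_\beta)-F_g(\phi_\beta)\bigr)$ in two ways. First, $F_g(\phi_\beta)=F_g(U_j\phi_\beta)$, so Theorem \ref{thm:lip} gives
\[
|\Delta_j|\le L(\gamma^j)\,\sup_t\Bigl\|\sum_\beta\T_{\gamma^j_t}(U_j\phi_\beta)\Bigr\|_2 .
\]
By Lemma \ref{lem:cont}, we may replace $U_j$ by $U$ in the limit. Now apply Lemma \ref{lem:approx}(3) at times $t$ that nearly attain the supremum. Since $U$ is a symmetry, \eqref{eq:sumT} yields
\begin{equation}\label{eq:upper}
\limsup|\Delta_j|/t_j\le\tfrac14\epsilon^2c\,\bigl(\lambda\|h\|_2+O(\lambda^{1/2})\bigr).
\end{equation}

Second, the quadratic form $-\frac12(R_{g_t}\,\cdot,\cdot)_{g_t}$ on $L^2$ depends smoothly on $t$. So \eqref{eq:linear} and Lemma \ref{lem:normal} give
\begin{equation}\label{eq:expand}
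\Delta_j=t_j\sum_\beta(\T_g(\phi_\beta),h)_g-\sum_\beta(\nabla_{X_j}\phi_\beta+A_j\phi_\beta,u_\beta)_g+o(t_j).
\end{equation}
The integrand of the second sum is $\epsilon^2$ times a quadratic polynomial in $\lambda$. The coefficient of $\lambda^2$ vanishes, because $\ip{\nabla a\cdot w}w=0$. The contribution of $A_j$ to the coefficient of $\lambda$ is
\[
\sum_\beta\ip{A_j(i\nabla a_\beta\cdot w_\beta)}{w_\beta}=\frac{\tr B}{\operatorname{rank}E_g}\operatorname{Re}\tr A_j=0,
\]
by \eqref{eq:density} and the symmetry of $B$. For the contribution of $X=X_j$, note that $\ip{iPw}w=\frac12\dv J$. Each $\beta$ therefore contributes
\begin{align*}
X(a)\ip{iPw}w+\ip{i\nabla_X(\nabla a\cdot w)}w
&=\tfrac12X(a)\dv J+\nabla^2a(X,J)+\tfrac12\ip{\nabla a}{\nabla_XJ}\\
&=\tfrac12\bigl\langle X,\ \dv(da\otimes J)+\nabla\ip{\nabla a}J\bigr\rangle,
\end{align*}
where the divergence acts on the second factor. These terms add up to $\frac12\ip X{\dv h}=0$.

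Thus only the constant term remains, and the second sum in \eqref{eq:expand} is $O(\epsilon^2t_j)$. By \eqref{eq:sumT},
\[
\liminf|\Delta_j|/t_j\ge\tfrac14\epsilon^2\bigl(\lambda\|h\|_2^2-O(1)\bigr).
\]
Compare this with \eqref{eq:upper}, divide by $\epsilon^2\lambda$, and let $\lambda\to\infty$. We obtain $c\ge\|h\|_2$. The last assertion holds because the length of a Lipschitz curve is the integral of its metric speed.
\end{proof}

\subsection{The critical exponent}\label{sec:sharp}

We finish by showing that the constraint has no effect at or below the exponent $\frac32-\frac1n$. The construction perforates the metric with many small holes, as in the homogenization theory of Cioranescu and Murat \cite{CM}. Each hole is a smoothed Schwarzschild singularity of negative mass.

\begin{theorem}\label{thm:sharp}
Let $M$ be any closed, connected manifold of dimension $n\ge3$. Let $1\le q\le\frac32-\frac1n$ and $\Lambda>0$, and put $\U=\{g\mid\int(\Sc_g^-)^q<\Lambda\}$. Then the path distance within $\U$ equals $d$. Consequently, $d_\U$ is given by \eqref{eq:mio} and does not separate points.
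\end{theorem}

\begin{proof}
Let $g_t$, $t\in[0,1]$, be a smooth path in $\M$ with endpoints in $\U$. We will deform it conformally into $\U$ while adding arbitrarily little length. Put $c_n=4\frac{n-1}{n-2}$, and fix $A>0$ with $c_nA\ge\max_t\|\Sc_{g_t}\|_\infty$.

Let $\Gamma\ge0$ be a smooth radial function on $\mathbb R^n\setminus\{0\}$, supported in the unit ball, with $\Delta\Gamma\ge0$ everywhere and $\Delta\Gamma=1$ at radii up to $\frac12$. Near the origin, it is a positive multiple of $\mathsf r^{2-n}$ plus a smooth function, where $\mathsf r$ is the radius. Choose a maximal $\kappa\varrho$-separated set $\{x_i\}$ for $g_0$. Here $\varrho$ is small, and $\kappa$ is fixed so that the $g_t$-balls of radius $\varrho/2$ about the $x_i$ cover $M$ for all $t$. Define
\[
G=G_t:=A\varrho^2\sum_i\Gamma\bigl(\operatorname{dist}_{g_t}(\cdot,x_i)/\varrho\bigr).
\]
The supports have bounded overlap, and $\mathsf r|\Gamma'|\le C(\Gamma+1)$. So away from the poles, with $C$ independent of $\varrho$,
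\begin{equation}\label{eq:holes}
\Delta G\ge A-C(G+\varrho^2),\qquad|\partial_tG|\le C(G+\varrho^2),\qquad\int G\le C\varrho^2 .
\end{equation}

For small $\delta>0$, choose a smooth, positive, convex function $\theta$ on $(-\infty,1]$ with $\theta(1)=1$. We require that $\theta'=0$ on $(-\infty,\delta^2]$, that $\theta'$ equal a constant in $[1,2]$ on $[\delta,1]$, and that
\[
\theta(y)\le2y,\qquad\theta''(y)\le\frac C{y|\log\delta|}\qquad\text{for }y\in[\delta^2,\delta].
\]
To construct it, take $\theta'$ to be a cut-off function of $\log y/\log\delta$ and $\theta(0)=\delta^2$, and then normalize. For $s\in(0,1]$ and $\sigma\in[0,1]$, the function
\[
v=1-\sigma+\sigma\theta(1-sG_t)
\]
extends smoothly over the poles, and $0<v\le1$. We consider the path $\tilde g=v^{4/(n-2)}g_t$, where $(t,s,\sigma)$ runs along the five segments
\[
(0,s_0,0)\to(0,s_0,1)\to(0,1,1)\to(1,1,1)\to(1,s_0,1)\to(1,s_0,0).
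\]
It joins $g_0$ to $g_1$.

Since $v\le1$, the conformal factor adds at most $C\|v'\|_2$ to the speed. We have
\[
|\partial_\sigma v|\le2\min\{G,1\},\qquad|\partial_sv|\le2(G/s)^{1/2},\qquad|\partial_tv|\le C(\min\{G,1\}+\varrho^2).
\]
By \eqref{eq:holes}, the new path has length at most $L(g_t)+C\varrho$, uniformly in $\delta$ and $s_0$.

For the curvature, the conformal transformation law gives
\[
\int(\Sc_{\tilde g}^-)^q\,d\mu_{\tilde g}=\int v^e\bigl[(\Sc\,v-c_n\Delta v)^-\bigr]^q\,d\mu_{g_t},\qquad e=\frac{2n-(n+2)q}{n-2}.
\]
The assumption $q\le\frac32-\frac1n$ is equivalent to $e\ge q-1$. By \eqref{eq:holes},
\[
\Sc\,v-c_n\Delta v\ge(\Sc\,v+c_n\sigma s\theta'A)-C(\min\{G,1\}+\varrho^2)-c_n\theta''|s\nabla G|^2 .
\]
We estimate the three terms on the right in $L^q(v^e\mu_{g_t})$.

The negative part of the first term is at most $\Sc^-_{g_t}$. On the middle segment, it vanishes where $1-G\ge\delta$, and it is at most $C\delta$ elsewhere. The second term has norm at most $C\varrho^{2/q}$.

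The third term is supported where $y:=1-sG$ lies in $[\delta^2,\delta]$. For small $\varrho$, this set consists of $O(\varrho^{-n})$ shells about the poles, at radius comparable to $\mathsf r_s=(s\varrho^n)^{1/(n-2)}$. On them, both $\partial_{\mathsf r}y$ and $|\nabla y|$ are comparable to $1/\mathsf r_s$. Integrating along rays, we get
\[
\int v^e(\theta'')^q|s\nabla G|^{2q}\le C\varrho^{-n}\,\mathsf r_s^{\,n-2q}\int_{\delta^2}^\delta(1-\sigma+\sigma\theta)^e(\theta'')^q\,dy .
\]
When $\sigma=1$, the last integral is at most $C|\log\delta|^{-q}\int_{\delta^2}^\delta y^{e-q}\,dy$. This tends to zero with $\delta$, because $e-q\ge-1$, with equality only if $q>1$. When $\sigma<1$, we have $s=s_0$, and the whole expression tends to zero with $s_0$, because $2q<n$.

If we choose first $\varrho$, then $\delta$ and then $s_0$ small enough, the new path therefore lies in $\U$. This proves the first assertion, and \eqref{eq:mio} gives the formula for $d_\U$. The estimate on the middle segment does not use the endpoints, so it also shows that $\U$ is nonempty. Being open, $\U$ contains non-isometric metrics of equal volume.
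\end{proof}

Our results leave some questions open. In dimensions three and four, we have only located the critical exponent between $\frac32-\frac1n$ and $\frac{13}{10}$. We do not know whether the spin hypothesis can be removed without passing to the full curvature tensor as in Remark \ref{rmk:forms}. It would also be interesting to describe the completion of $(\U/\D,d_\U)$, whose points are natural candidates for singular spaces with scalar curvature bounded below.

\end{document}
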